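# Polytope Scheduling with Perturbed Budgets: Reservation Prices and Scalable Non-Clairvoyant Algorithms

Claude

*Autonomous unpublished manuscript*

## Abstract

Polytope scheduling is a general model of resource sharing over time, in which jobs of unknown size arrive online and their processing rates must lie in a packing polytope. Its leading algorithm, Proportional Fairness, computes a Fisher market equilibrium among the active jobs, with their weights as budgets. However, for weighted flow time this algorithm needs speed $2+\varepsilon$ even on one machine, and speed $1+\varepsilon$ has been known to suffice only in special environments, such as unrelated machines. In this work, we give each job a reservation price and perturb its budget using the multiplier of this additional linear constraint. With reservation prices chosen by a descending sweep, we obtain a deterministic non-clairvoyant algorithm that is $(1+\varepsilon)$-speed $O(1/\varepsilon^2)$-competitive on every support-submodular polytope. This class includes polymatroids and generalized flows, and the best earlier speed for it was $2+\varepsilon$. No constant ratio is possible at speed $1$, so the result settles the speed that the class requires.

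We then apply the same market when resources are complements. For any fixed number of resources, we obtain a constant ratio at speed $1+\varepsilon$ with arbitrary concave rate functions and job-specific linear constraints. For packing constraints with at most $c$ ones per column, we lower the best known speed from $2c+\varepsilon$ to $c+\varepsilon$. In particular, speed $2+\varepsilon$ suffices for non-clairvoyant graph scheduling.

## 1 Introduction

The competitive analysis of schedulers that do not know the sizes of their jobs goes back to Motwani, Phillips and Torng [1]. They showed that no such *non-clairvoyant* algorithm has a constant competitive ratio for total flow time, even on one machine. Kalyanasundaram and Pruhs [2] then showed that an arbitrarily small increase in speed restores a constant ratio. Algorithms with this property are called *scalable*. They have since been found for weighted jobs [3], for speed-up curves [4] and for unrelated machines [5].

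Im, Kulkarni and Munagala [6] placed these environments in a single model, the Polytope Scheduling Problem (PSP), in which the vector of processing rates is restricted to a packing polytope. They also connected the model to market equilibria. Their algorithm, Proportional Fairness (PF), treats each active job as a buyer whose budget is its weight and solves the Eisenberg–Gale program [7]. They proved that speed $e+\varepsilon$ gives PF a constant ratio for weighted flow time on a class that includes polymatroids. Recently, Jäger, Lindermayr and Zondervan [8] reduced the speed to $2+\varepsilon$ on the class of *support-submodular* polytopes, which contains polymatroids, generalized flows and unrelated machines.

The strength of these results is that one convex program serves every environment. However, the speed $2+\varepsilon$ cannot be improved for PF, even on one machine [9]. The known scalable non-clairvoyant algorithms rely on the structure of machines, and the general scalable algorithms of Chen, Im and Petety [10] need the job sizes. It has therefore remained open whether a scalable non-clairvoyant algorithm exists for support-submodular polytopes, or even for polymatroids.

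In this work, we answer this question affirmatively. We describe our allocation through perturbed budgets, as used by Jalota, Pavone, Qi and Ye [11] for Fisher markets in which buyers have their own linear constraints. In such a market, a buyer's coefficient in the Eisenberg–Gale objective differs from its spending. The difference is the multiplier of each of its constraints times the right-hand side of that constraint. They compensate for this difference in order to clear a given market. In our market, a constraint on prices creates a similar difference, which determines how much each job spends.

### 1.1 Our Contribution

We first introduce a market in which every active job has an inflated budget and a *reservation price*, which is the most it will pay per unit of processing. The allocation of this market is the PF allocation for perturbed budgets. We identify three conditions on the reservation prices under which it is competitive (Theorem 1). Throughout, we write
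$$\Lambda(\varepsilon)=\frac{2(1+\varepsilon)(2+\varepsilon)}{\varepsilon^2}.$$

Our main result is that a descending sweep meets these conditions on every support-submodular polytope. The resulting algorithm is $(1+\varepsilon)$-speed $\Lambda(\varepsilon)$-competitive for weighted flow time (Theorem 2), and it has a polynomial-time variant (Proposition 3). We then construct reservation prices for two classes that are not support submodular (Theorems 3 and 4). Table 1 compares the speeds.

| Environment | Best earlier speed | This work |
|---|---|---|
| Support-submodular polytopes, including polymatroids and generalized flows | $2+\varepsilon$ [8] | $1+\varepsilon$ |
| Fixed number of resources, concave rate functions | no scalable algorithm known to us | $1+\varepsilon$ |
| Graph scheduling | $4+\varepsilon$ [8] | $2+\varepsilon$ |
| Binary packing constraints with at most $c$ ones per column | $2c+\varepsilon$ [8] | $c+\varepsilon$ |

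*Table 1: Speeds at which a non-clairvoyant algorithm has a constant ratio for weighted flow time.*

The speeds in the first two rows are optimal by [1], since both classes contain the single machine. We do not claim that the speeds in the other two rows are optimal, or that the dependence of the ratio on $\varepsilon$ is optimal. On unrelated machines our ratio has the same order as that of [5].

### 1.2 Related Work

We first describe the model. Job $j\in[n]$ has a release time $r_j\ge0$, a weight $w_j>0$ and a size $p_j>0$. The feasible rates form a compact, convex, downward-closed set $P\subseteq\mathbb R^n_{\ge0}$, and we assume that $\bar y_j=\max\{y_j:y\in P\}$ is positive for each $j$. A schedule with speed $s$ uses a rate vector in $sP$ at every time. Job $j$ completes at the first time $C_j$ at which it has received $p_j$ units of processing. It is *active* during $[r_j,C_j)$, and only active jobs receive processing. The objective is the weighted flow time $\sum_jw_j(C_j-r_j)$.

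A non-clairvoyant algorithm knows the weights of the released jobs and the restriction of $P$ to these jobs. It learns $p_j$ only when $j$ completes.

**Definition 1** (Scalable Algorithm). An algorithm is *$s$-speed $c$-competitive* if its objective with speed $s$ is at most $c$ times that of every schedule with speed $1$. It is *scalable* on a class of instances if, for each $\varepsilon>0$, it can be made $(1+\varepsilon)$-speed $c(\varepsilon)$-competitive on that class.

For a set $A$ of active jobs, let $P_A$ consist of the vectors in $P$ that are supported on $A$. PF chooses the rates that solve
$$\max_{y\in P_A}\ \sum_{j\in A}w_j\log y_j. \tag{1}$$
Its analysis in [8] is based on the values
$$H(\alpha,S)=\max_{y\in P}\sum_{j\in S}\alpha_jy_j,\qquad \alpha\ge0,\ S\subseteq[n].$$

**Definition 2** (Support Submodularity [8]). The set $P$ is *support submodular* if $S\mapsto H(\alpha,S)$ is submodular for every $\alpha\ge0$.

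It is shown in [8] that unrelated machines, polymatroids, generalized flows and concave speed-up curves have this property. Some restriction on $P$ is needed, since no deterministic non-clairvoyant algorithm for general PSP has a constant ratio at speed $o(\sqrt{\log n})$ [6]. For the guarantees of PF on weighted completion time, see [8, 12].

Two scalable algorithms are close to ours. Edmonds and Pruhs [4] share the processors among the most recently released jobs. Their analysis uses a potential that multiplies a job's rank by its lag behind the optimum, and we use a potential of the same form with prices in place of ranks. The SelfishMigrate algorithm [5] extends rank-based sharing to unrelated machines and relies on virtual utilities that never decrease. Our requirement that prices never increase plays the same role.

The comparison between $H(\alpha,S)$ and the weight of $S$ comes from [8]. There, prices are constructed for a fixed order of the jobs in order to prove that the offline optimum is concave in the job sizes. We instead maintain prices online and use them to determine the allocation.

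On the market side, program (2) below is the Eisenberg–Gale program for buyers who may keep money, due to Chen, Ye and Zhang [13]. It also describes pacing equilibria in first-price auctions [14]. From [11] we take the interpretation of the multipliers of individual constraints as budget perturbations. We prove the identity that we need directly.

**Organization:** Section 2 defines the market and bounds its flow time in terms of the reservation prices. Section 3 constructs these prices for support-submodular polytopes. Section 4 treats complementary resources, and Section 5 concludes. The longer proofs are in the Appendix.

## 2 A Social Optimization Problem with Reservation Prices

In this section, we reduce the scheduling problem to the choice of reservation prices. We define the market in Section 2.1 and derive its budget perturbations in Section 2.2. We bound the total spending from below in Section 2.3 and convert this bound into a competitive ratio in Section 2.4. None of these results requires support submodularity.

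### 2.1 A Market with Perturbed Budgets

Fix a set $A$ of active jobs and a constant $K>0$, and write $w(S)=\sum_{j\in S}w_j$. Job $j$ receives the budget $Kw_j$ and a reservation price $\alpha_j>0$. We replace (1) by
$$\max_{y\in P_A,\ \delta\in\mathbb R^A_{\ge0}}\ \sum_{j\in A}\Big(Kw_j\log(y_j+\delta_j)-\alpha_j\delta_j\Big). \tag{2}$$
Only $y_j$ represents actual processing. The variable $\delta_j$ is the multiplier of the linear constraint $\pi_j\le\alpha_j$ in the dual program, which minimizes $H(\pi,A)-\sum_jKw_j\log\pi_j$ over the unit prices $\pi$.

### 2.2 The Optimality Conditions Determine the Perturbations

The next proposition shows that each budget is reduced by this multiplier times the right-hand side of its constraint, in the manner of [11].

**Proposition 1** (Budget Perturbation). *Program (2) has an optimal solution $(y,\delta)$. Define*
$$\pi_j=\frac{Kw_j}{y_j+\delta_j},\qquad m_j=Kw_j-\delta_j\alpha_j .$$
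*Then the following hold.*

1. *We have $\pi_j\le\alpha_j$ for every $j$, and $m_j=Kw_j$ whenever $\pi_j<\alpha_j$.*
2. *We have $m_j=\pi_jy_j$ for every $j$, and $\sum_{j\in A}m_j=H(\pi,A)$.*
3. *The vector $y$ solves (1) with the weights $w_j$ replaced by $m_j$, where terms with $m_j=0$ are omitted.*

The proof is in Appendix A.1. We call $m_j$ the *perturbed budget* of job $j$. A job that is charged less than its reservation price spends its whole budget, while any other job may spend only part of it.

### 2.3 Total Spending Is Close to the Robust Value

A non-clairvoyant algorithm should not concentrate on a set of jobs of small weight, because these may be the jobs that an optimal schedule postpones. We therefore measure how much of $H(\alpha,A)$ survives the removal of jobs.

**Definition 3** (Robust Value). The *robust value* of the prices $\alpha$ on $A$ is
$$V(\alpha,A)=\min_{E\subseteq A}\big\{H(\alpha,A\setminus E)+w(E)\big\}.$$

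**Proposition 2** (Lower Bound on Spending). *The perturbed budgets satisfy*
$$0\le m_j\le\min\{Kw_j,\ \alpha_jy_j\}\quad(j\in A),\qquad \sum_{j\in A}m_j\ \ge\ \frac{K}{K+1}\,V(\alpha,A). \tag{3}$$

*Proof.* The bounds on $m_j$ follow from its definition and Proposition 1. Let $M=\sum_jm_j$ and $E=\{j\in A:\pi_j<\alpha_j\}$. Every job in $E$ spends $Kw_j$, so $w(E)\le M/K$. Outside $E$ we have $\pi_j=\alpha_j$. Hence
$$M=H(\pi,A)\ge H(\alpha,A\setminus E)\ge V(\alpha,A)-w(E)\ge V(\alpha,A)-M/K,$$
which gives the last inequality in (3). ∎

Thus a large $K$ lets the market collect almost all of the robust value, while the spending of each job remains proportionally bounded by its weight.

### 2.4 Stable Prices Give Competitive Schedules

An *event* is a time at which jobs are released or completed. A *price rule* assigns positive reservation prices to the active jobs at each event, using only information that is available to a non-clairvoyant algorithm.

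**Definition 4** (Stable Price Rule). A price rule is *$(\gamma,\kappa)$-stable* if the following hold for every sequence of events.

- **(S1)** The price of a job never increases while it is active.
- **(S2)** After every event, $H(\alpha,A)\le\gamma\,V(\alpha,A)$.
- **(S3)** After every event, $w(A)\le\kappa\,V(\alpha,A)$.

> **Algorithm 1: Scheduling with Perturbed Budgets**
>
> **Input:** a $(\gamma,\kappa)$-stable price rule and $\varepsilon>0$.
>
> Set $K=1+2/\varepsilon$ and $s=\gamma(1+\varepsilon)$. At each event:
> 1. Update the active set $A$, and obtain $\alpha$ from the price rule.
> 2. Compute an optimal solution $(y,\delta)$ of (2).
> 3. Process each job $j\in A$ at rate $sy_j$ until the next event.

**Theorem 1** (Flow Time under Stable Prices). *Algorithm 1 is $\gamma(1+\varepsilon)$-speed $\kappa\Lambda(\varepsilon)$-competitive for weighted flow time.*

*Proof sketch.* We compare the algorithm with a schedule of speed $1$. The potential is the sum, over active jobs, of the reservation price times the amount by which the algorithm lags behind on that job. By (S1), it never increases at an event. By (S2), the other schedule raises it at rate at most $\gamma V$. By (3), the algorithm lowers it at rate at least $\gamma(1+\varepsilon/2)V$, except for what it spends on jobs that the other schedule has not finished. That spending is at most $sK$ times the weight of those jobs. Finally, (S3) compares the net decrease with the algorithm's active weight.

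The complete proof is in Appendix A.2. The parameter $\gamma$ determines the speed, while $\kappa$ affects only the ratio. A scalable algorithm therefore follows from any price rule with $\gamma=1$ and bounded $\kappa$.

## 3 A Descending Sweep to Determine Reservation Prices

We now construct such a rule for support-submodular polytopes. Section 3.1 describes the rule, and Section 3.2 proves the main result. Section 3.3 interprets the prices, and Section 3.4 discusses their computation.

### 3.1 The Sweep Algorithm

A price can never be raised, so it must remain high enough whichever other jobs complete. This leads to one requirement for every subset of the active jobs.

**Definition 5** (Covering Prices). Prices $\alpha$ are *covering* on $A$ if $H(\alpha,S)\ge w(S)$ for all $S\subseteq A$. A set $S$ is *tight* if equality holds.

Covering prices satisfy
$$V(\alpha,A)=w(A). \tag{4}$$
Indeed, every term in Definition 3 is at least $w(A)$, and $E=A$ attains this value. It remains to make $H(\alpha,A)$ small, which we do by lowering the prices as far as possible.

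> **Algorithm 2: Descending Sweep**
>
> At each event, with new active set $A$:
> 1. Keep the prices of the previously active jobs that remain in $A$. Give each newly released job $j$ the price $w(A)/\bar y_j$.
> 2. Visit the jobs of $A$ once, in order of release. On visiting $j$, lower $\alpha_j$ to the least value at which $\alpha$ is covering on $A$.

### 3.2 Support-Submodular Polytopes Admit a Scalable Algorithm

The following theorem is our main result.

**Theorem 2** (Scalability under Support Submodularity). *Let $P$ be support submodular. After each event, the prices of Algorithm 2 are covering and satisfy $H(\alpha,A)=w(A)$, and the rule is $(1,1)$-stable. Consequently, for every $\varepsilon>0$, Algorithm 1 with this rule is $(1+\varepsilon)$-speed $\Lambda(\varepsilon)$-competitive for weighted flow time.*

*Proof.* We first show, by induction over events, that the prices are covering after step 1. A set $S\subseteq A$ without a new job satisfied its requirement after the previous event, and its prices have not changed. If $S$ contains a new job $j$, then
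$$H(\alpha,S)\ge\alpha_j\bar y_j=w(A)\ge w(S).$$

The function $H$ is continuous and nondecreasing in $\alpha$, so the least value in step 2 exists. It is at least $w_j/\bar y_j>0$, by the requirement for $\{j\}$. Step 2 keeps the prices covering and never raises them. This proves (S1), and (S3) follows from (4).

Immediately after $j$ is visited, some set $S_j$ containing $j$ is tight. Otherwise each of the finitely many requirements involving $j$ would be strict, and $\alpha_j$ could be lowered further. Later reductions cannot increase $H(\alpha,S_j)$, and they keep it at least $w(S_j)$. So every $S_j$ is tight at the end of the sweep.

For the final prices, let $f(S)=H(\alpha,S)-w(S)$. This function is submodular and nonnegative on the subsets of $A$. Therefore
$$f(S\cup S')\le f(S)+f(S')-f(S\cap S')\le f(S)+f(S').$$
The sets $S_j$ have union $A$, so
$$0\le f(A)\le\sum_{j\in A}f(S_j)=0. \tag{5}$$
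Hence $H(\alpha,A)=w(A)=V(\alpha,A)$, which is (S2) with $\gamma=1$. The last claim follows from Theorem 1. ∎

Support submodularity is used only to obtain (5). In particular, we do not assume that the PF rates increase when a job leaves. That assumption underlies the analysis in [6], and it fails on unrelated machines [12].

### 3.3 Economic Interpretation of the Prices

A reservation price measures the congestion that a job has found during its stay. It falls when competing jobs leave, and it does not rise when new jobs arrive. A job that arrives in a congested market is therefore willing to pay more than the jobs that were already waiting.

For example, consider one machine with $k$ active jobs of unit weight. Prices are covering exactly when the $i$-th smallest price is at least $i$ for every $i$. The sweep thus assigns the prices $1,2,\dots,k$ in order of release. If the market price of the machine is $\theta$, each job with $\alpha_j>\theta$ spends $K$, and each job with $\alpha_j<\theta$ spends nothing. Up to rounding, the latest $k/(K+1)$ jobs share the machine equally, as in the algorithm of Edmonds and Pruhs [4]. On a general polytope, program (2) decides which jobs compete with one another.

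### 3.4 Implementation Details

The definition of covering prices involves exponentially many sets, and program (2) has a logarithmic objective. Neither prevents an efficient implementation.

**Proposition 3** (Polynomial-Time Implementation). *Let $P$ be a rational support-submodular polytope over which linear functions can be optimized in polynomial time. For rational weights and rational $\varepsilon,\eta>0$, there is a non-clairvoyant algorithm that takes polynomial time per event and is $(1+\eta)(1+\varepsilon)$-speed $\Lambda(\varepsilon)$-competitive.*

The proof is in Appendix A.3. It restricts the prices to a grid and tests the covering requirements by submodular minimization. It also replaces (2) by a linear program whose solution still satisfies (3).

## 4 Reservation Prices for Complementary Resources

When jobs need several resources at once, $H(\alpha,\cdot)$ need not be submodular, and (5) may fail. Theorem 1 still applies if the prices are chosen differently. We consider a fixed number of resources in Section 4.1 and sparse packing constraints in Section 4.2.

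### 4.1 A Fixed Number of Resources Admits a Scalable Algorithm

Suppose that there are $D$ divisible resources, each with capacity one. On its release, job $j$ reveals a compact convex set $X_j\subseteq\mathbb R^D_{\ge0}\times\mathbb R_{\ge0}$ that contains the origin. A pair $(x,\rho)\in X_j$ means that the bundle $x$ allows the job to run at rate $\rho$. The feasible rates are
$$P=\Big\{y\ge0:\ \text{there are }(x_j,\rho_j)\in X_j\text{ with }y_j\le\rho_j\text{ for all }j\text{ and }\sum_jx_j\le\mathbf 1\Big\}. \tag{6}$$
This model includes multidimensional scheduling [6], in which a job needs the resources in fixed proportions and has a maximum rate. It also includes continuous concave rate functions together with job-specific linear constraints of the kind studied in [11].

**Theorem 3** (Scalability with a Fixed Number of Resources). *Let $P$ be given by (6), let $\varepsilon>0$, and put $L=\lceil D/\varepsilon\rceil$. There is a deterministic non-clairvoyant algorithm that is $(1+\varepsilon)^2$-speed $D(L+1)^{D-1}\Lambda(\varepsilon)$-competitive for weighted flow time.*

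*Proof sketch.* We round the direction of each bundle to one of $T\le D(L+1)^{D-1}$ grid vectors, at the cost of a factor $1+\varepsilon$ in speed. We then form an auxiliary market in which every grid direction is a separate good of capacity one. This market is support submodular, so Algorithm 2 provides prices for it. The actual market offers at most one unit of each direction, and lowering the capacities can only reduce the value lost when jobs are removed. The same prices are therefore $(1,T)$-stable in the rounded market.

The complete proof is in Appendix A.4. For fixed $D$ and $\varepsilon\le1$, the ratio is $O(\varepsilon^{-(D+1)})$. It does not depend on the number of jobs or on their rate functions.

### 4.2 Sparse Constraints Require Speed at Most $c+\varepsilon$

We next allow any number of resources, but let each job use only a few of them. Let $B$ be a binary matrix with between $1$ and $c$ ones in every column, and suppose that
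$$\{y\in\{0,1\}^n:By\le\mathbf 1\}\ \subseteq\ P\ \subseteq\ \{y\ge0:By\le\mathbf 1\}. \tag{7}$$
The column of a job is revealed on its release. In *graph scheduling*, the jobs are the edges of a multigraph and $P$ is its matching polytope, so (7) holds with $c=2$.

**Theorem 4** (Sparse Packing Constraints). *Under (7), there is a $(c,1)$-stable price rule. Hence, for every $\varepsilon>0$, there is a deterministic non-clairvoyant algorithm that is $c(1+\varepsilon)$-speed $\Lambda(\varepsilon)$-competitive for weighted flow time.*

*Proof.* Order the jobs by release time, breaking ties by index. Two jobs *conflict* if their columns have a one in a common row, and each job conflicts with itself. Let $\alpha_j$ be the total weight of the active jobs that conflict with $j$ and are no later than $j$ in the order. This set of jobs only shrinks while $j$ is active, which proves (S1).

Given $S\subseteq A$, repeatedly select the latest remaining job of $S$ and remove all remaining jobs that conflict with it. When $j$ is selected, the removed weight is at most $\alpha_j$. The selected jobs are pairwise conflict-free, so their indicator vector lies in $P$. Thus $H(\alpha,S)\ge w(S)$, and (4) gives $V(\alpha,A)=w(A)$. This proves (S3).

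Let $W_d=\sum_{j\in A}B_{dj}w_j$ for each row $d$. Then $\alpha_j\le\sum_dB_{dj}W_d$. For every $y\in P$,
$$\sum_{j\in A}\alpha_jy_j\le\sum_dW_d\sum_{j\in A}B_{dj}y_j\le\sum_dW_d\le c\,w(A),$$
which proves (S2). Theorem 1 completes the proof. ∎

For graph scheduling, Theorem 4 attains the speed $2+\varepsilon$ and the ratio $O(1/\varepsilon^2)$ that Dinitz and Moseley [15] obtained with knowledge of the job sizes. The greedy argument above is in the spirit of their analysis.

## 5 Conclusions and Future Work

In this work, we showed that the factor of two in the speed of Proportional Fairness can be removed by perturbing its budgets. The perturbations come from the multipliers of reservation-price constraints, and a descending sweep determines the reservation prices. This gives scalable non-clairvoyant algorithms for all support-submodular polytopes and for any fixed number of resources. It also halves the speed known to suffice under sparse packing constraints.

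Several questions remain. First, a single machine admits the ratio $O(1/\varepsilon)$ at speed $1+\varepsilon$ [2, 3], and we do not know whether every support-submodular polytope does. Second, our results do not determine the optimal speed for graph scheduling. They also do not determine it for the polytopes of [6] on which PF is monotone, when the number of resources is unbounded. Finally, it would be useful to know whether the exponential dependence on $D$ in Theorem 3 is necessary.

## Appendix A

### A.1 Proof of Proposition 1

With $\log0=-\infty$, the objective of (2) is upper semicontinuous, and it is finite whenever $\delta>0$. Since $\alpha>0$ and $P_A$ is compact, it tends to $-\infty$ as $\|\delta\|\to\infty$, uniformly in $y$. Hence a maximizer $(y,\delta)$ exists, and $y_j+\delta_j>0$ for all $j\in A$.

The partial derivative with respect to $\delta_j$ is $\pi_j-\alpha_j$. Optimality gives
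$$\pi_j\le\alpha_j,\qquad \delta_j(\alpha_j-\pi_j)=0 .$$
If $\pi_j<\alpha_j$, then $\delta_j=0$ and $m_j=Kw_j$. This proves the first claim. The same conditions give
$$\pi_jy_j=Kw_j-\pi_j\delta_j=Kw_j-\alpha_j\delta_j=m_j .$$

The gradient with respect to $y$ is $\pi$. As $P_A$ is convex, optimality implies
$$\sum_{j\in A}\pi_jy'_j\le\sum_{j\in A}\pi_jy_j\qquad\text{for all }y'\in P_A.$$
Since $P$ is downward closed, the right-hand side equals $H(\pi,A)$. This proves the second claim.

Finally, $m_j>0$ exactly when $y_j>0$, and then $m_j/y_j=\pi_j$. For $y'\in P_A$, the inequality $\log a\le a-1$ yields
$$\sum_{j:m_j>0}m_j\log\frac{y'_j}{y_j}\le\sum_{j:m_j>0}\pi_j(y'_j-y_j)\le\sum_{j\in A}\pi_j(y'_j-y_j)\le0 .$$
This proves the third claim. ∎

### A.2 Proof of Theorem 1

Write $A(t)$, $\alpha(t)$, $y(t)$ and $m(t)$ for the quantities computed by Algorithm 1 at the last event up to time $t$. Put $V(t)=V(\alpha(t),A(t))$.

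**Termination.** If $A(t)$ is nonempty, then $V(t)>0$ by (S3). By (3), some job then has a positive rate, and this rate is constant until the next event. So the next event occurs in finite time. There are at most $2n$ events, and therefore all jobs complete.

**The potential.** Fix a schedule of speed $1$ with finite objective, rates $y^*(t)$ and active sets $A^*(t)$. Let $q_j(t)$ and $q_j^*(t)$ be the processing that job $j$ has received by time $t$ in the algorithm's schedule and in this schedule. Define
$$z_j(t)=\max\{q_j^*(t)-q_j(t),0\},\qquad \Phi(t)=\sum_{j\in A(t)}\alpha_j(t)\,z_j(t).$$
Each $z_j$ is nonnegative and Lipschitz continuous.

**Changes at events.** We have $z_j(r_j)=0$, since neither schedule has processed $j$ at that time. At the algorithm's completion time $C_j$ we also have $z_j(C_j)=0$, since $q_j(C_j)=p_j\ge q_j^*(C_j)$. Adding and removing jobs therefore leaves $\Phi$ unchanged. By (S1), changing the prices cannot increase it.

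Moreover, $\Phi$ is zero before the first event and after the last one. Since it has no upward jumps and is Lipschitz between events,
$$\int_0^\infty\Phi'(t)\,dt\ge0. \tag{8}$$

**Changes between events.** The following statements hold for almost every $t$, which we omit from the notation.

- If $j\in A\setminus A^*$, the other schedule has completed $j$. Then $q_j^*=p_j>q_j$, and so $z_j'=-sy_j$.
- If $j\in A\cap A^*$, then $z_j'\le y_j^*$, because $q_j$ and $q_j^*$ are nondecreasing.

Using these facts, then $y^*\in P$ and the bounds on $m_j$ in (3), we obtain
$$
\begin{aligned}
\Phi'&\le\sum_{j\in A}\alpha_jy_j^*-s\sum_{j\in A\setminus A^*}\alpha_jy_j\\
&\le H(\alpha,A)-s\sum_{j\in A\setminus A^*}m_j\\
&\le H(\alpha,A)-s\sum_{j\in A}m_j+sK\,w(A^*).
\end{aligned}
$$
Our choices of $s$ and $K$ give
$$\frac{sK}{K+1}=\gamma(1+\varepsilon)\,\frac{2+\varepsilon}{2+2\varepsilon}=\gamma\Big(1+\frac\varepsilon2\Big).$$
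By (S2), the last inequality in (3), and (S3),
$$
\begin{aligned}
\Phi'&\le\gamma V-\gamma\Big(1+\frac\varepsilon2\Big)V+sK\,w(A^*)\\
&\le-\frac{\gamma\varepsilon}{2\kappa}\,w(A)+sK\,w(A^*).
\end{aligned}
\tag{9}
$$

**Integration.** The weighted flow time of a schedule is the integral of its active weight. Combining (8) and (9) gives
$$\int_0^\infty w(A(t))\,dt\le\frac{2\kappa sK}{\gamma\varepsilon}\int_0^\infty w(A^*(t))\,dt .$$
The factor on the right equals $2\kappa(1+\varepsilon)(2+\varepsilon)/\varepsilon^2=\kappa\Lambda(\varepsilon)$. ∎

### A.3 Proof of Proposition 3

We use two results from [16]. A submodular function can be minimized in polynomial time from its values. Linear optimization and separation over a rational polytope are polynomial-time equivalent.

**Prices.** Restrict $\alpha_j$ to integer multiples of $\Delta_j=\eta w_j/\bar y_j$. In step 1 of Algorithm 2, round the initial price up to this grid. In step 2, choose the least grid value at which the prices are covering. As in the proof of Theorem 2, the prices remain positive and covering, and they never increase.

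Immediately after $j$ is visited, lowering $\alpha_j$ by $\Delta_j$ would violate the requirement of some set $S_j$ containing $j$. Such a reduction changes $H(\alpha,S_j)$ by at most $\Delta_j\bar y_j=\eta w_j$. Hence $f(S_j)\le\eta w_j$, where $f=H(\alpha,\cdot)-w$. Later reductions preserve this bound.

The subadditivity used in (5) now gives $f(A)\le\eta\,w(A)$. Together with (4), this shows that the rule is $(1+\eta,1)$-stable.

The price of $j$ ranges over at most $w([n])/(\eta w_j)+2$ grid values, so it can be found by binary search. Each test asks whether the submodular function $f$ has minimum zero, and each value of $f$ requires one linear optimization over $P$. The grids keep the encoding lengths of the prices polynomially bounded over all events.

**Rates.** Replace (2) by the linear program
$$\max\Big\{\sum_{j\in A}\alpha_jy_j:\ y\in P_A,\ \ \alpha_jy_j\le Kw_j\ \text{ for all }j\in A\Big\}.$$
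It can be solved in polynomial time, since a separation algorithm for $P$ gives one for its feasible region.

Let $m$ be the perturbed budgets of an optimal solution of (2). By (3) and downward closure, the vector $(m_j/\alpha_j)_{j\in A}$ is feasible for the linear program. Its optimal value is therefore at least $\frac K{K+1}V(\alpha,A)$. So an optimal solution $\tilde y$ satisfies (3) with $\tilde m_j=\alpha_j\tilde y_j$.

The proof of Theorem 1 uses only the feasibility of the rates and (3). It therefore applies with $\gamma=1+\eta$ and $\kappa=1$. ∎

### A.4 Proof of Theorem 3

We first construct the rounded and auxiliary markets, then prove a substitution inequality, and finally verify stability. Throughout, $\|\cdot\|$ is the maximum norm.

#### A.4.1 Rounding the Bundles

Let
$$\mathcal N=\Big\{v\in\{0,\tfrac1L,\dots,1\}^D:\ \|v\|=1\Big\},\qquad T=|\mathcal N|\le D(L+1)^{D-1}.$$
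We say that $v\in\mathcal N$ *fits* a bundle $x$ if
$$\|x\|\,v\ \le\ x\ \le\ \|x\|\Big(v+\frac1L\mathbf 1\Big).$$
Every $v$ fits $x=0$. For $x\ne0$, rounding down the entries of $x/\|x\|$ gives a fitting vector.

Let $e_v$ be the unit vectors of $\mathbb R^{\mathcal N}$, and define
$$\hat X_j=\operatorname{conv}\big\{(\|x\|e_v,\rho):\ (x,\rho)\in X_j,\ v\text{ fits }x\big\}.$$
The generating set is compact and contains the origin, so the same holds for $\hat X_j$. For a capacity vector $\xi\in\mathbb R^{\mathcal N}_{\ge0}$, let
$$Q(\xi)=\Big\{y\ge0:\ \text{there are }(\zeta_j,\rho_j)\in\hat X_j\text{ with }y_j\le\rho_j\text{ for all }j\text{ and }\sum_j\zeta_j\le\xi\Big\}.$$
Finally, let
$$\Xi=\Big\{\xi\ge0:\ \sum_{v}\xi_v\,v\le\mathbf 1\Big\},\qquad \hat P=\bigcup_{\xi\in\Xi}Q(\xi).$$

The set $\hat P$ is obtained from the definition of $Q$ by replacing its last constraint with $\sum_j\sum_v\zeta_{jv}v\le\mathbf 1$. Thus both $\hat P$ and $Q(\xi)$ are compact, convex and downward closed. Their restrictions to the released jobs are known online.

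Every $v\in\mathcal N$ has an entry equal to one and no larger entry. Consequently,
$$\xi\le\mathbf 1\ \text{ and }\ \sum_v\xi_v\le D\quad\text{for all }\xi\in\Xi,\qquad\text{and}\qquad\frac1T\mathbf 1\in\Xi. \tag{10}$$

**Lemma 1** (Cost of Rounding). *We have $P\subseteq\hat P\subseteq(1+\varepsilon)P$.*

*Proof.* Let $y\in P$ be witnessed by pairs $(x_j,\rho_j)$, and let $v_j$ fit $x_j$. The points $(\|x_j\|e_{v_j},\rho_j)$ witness $y\in\hat P$, since
$$\sum_j\|x_j\|v_j\le\sum_jx_j\le\mathbf 1.$$

Conversely, let $y\in Q(\xi)$ with $\xi\in\Xi$ be witnessed by pairs $(\zeta_j,\rho_j)$. Write each pair as a convex combination of generators of $\hat X_j$. The same combination of the underlying points of $X_j$ is a point $(x_j,\rho_j)\in X_j$ with
$$x_j\le\sum_v\zeta_{jv}\Big(v+\frac1L\mathbf 1\Big).$$
By (10), $\sum_jx_j\le(1+D/L)\mathbf 1\le(1+\varepsilon)\mathbf 1$. Each $X_j$ is convex and contains the origin, so dividing these points by $1+\varepsilon$ shows that $y/(1+\varepsilon)\in P$. ∎

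#### A.4.2 A Substitution Inequality

Fix $\alpha\ge0$ and define
$$G(S,\xi)=\max_{y\in Q(\xi)}\sum_{j\in S}\alpha_jy_j .$$
The next lemma is an instance of the lattice argument of Topkis [18], and we give its proof in full.

**Lemma 2** (Substitution Inequality). *For all job sets $S,S'$ and capacity vectors $0\le\xi\le\xi'$,*
$$G(S\cup S',\xi)+G(S\cap S',\xi')\le G(S,\xi)+G(S',\xi'). \tag{11}$$

*Proof.* For $\mu\in\mathbb R^{\mathcal N}_{\ge0}$, let
$$\varphi_j(\mu)=\max_{(\zeta,\rho)\in\hat X_j}\big\{\alpha_j\rho-\langle\mu,\zeta\rangle\big\}.$$
Jobs outside $S$ can be assigned the origin. Hence $G(S,\xi)$ is the maximum over $\prod_{j\in S}\hat X_j$ of
$$\inf_{\mu\ge0}\Big\{\sum_{j\in S}\alpha_j\rho_j+\Big\langle\mu,\ \xi-\sum_{j\in S}\zeta_j\Big\rangle\Big\}.$$
The minimax theorem [17] allows us to exchange the maximum and the infimum of a continuous function that is affine in each argument, provided that both domains are convex and one is compact. Therefore
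$$G(S,\xi)=\inf_{\mu\ge0}\Big\{\langle\mu,\xi\rangle+\sum_{j\in S}\varphi_j(\mu)\Big\}. \tag{12}$$

A linear function on $\hat X_j$ attains its maximum at a generator. So $\varphi_j(\mu)=\max_v\varphi_{jv}(\mu_v)$, where
$$\varphi_{jv}(a)=\max\big\{\alpha_j\rho-a\|x\|:\ (x,\rho)\in X_j,\ v\text{ fits }x\big\}$$
is nonincreasing in $a$. Write $\vee$ and $\wedge$ for the coordinatewise maximum and minimum. For all $\mu,\nu\ge0$, it follows that
$$\varphi_j(\mu\wedge\nu)=\max\{\varphi_j(\mu),\varphi_j(\nu)\},\qquad \varphi_j(\mu\vee\nu)\le\min\{\varphi_j(\mu),\varphi_j(\nu)\}.$$
Considering separately the jobs in $S\cap S'$, in $S\setminus S'$ and in $S'\setminus S$, we obtain
$$\sum_{j\in S\cup S'}\varphi_j(\mu\vee\nu)+\sum_{j\in S\cap S'}\varphi_j(\mu\wedge\nu)\le\sum_{j\in S}\varphi_j(\mu)+\sum_{j\in S'}\varphi_j(\nu).$$

Moreover, $(\mu\vee\nu)-\mu=\nu-(\mu\wedge\nu)\ge0$. Since $\xi\le\xi'$, this gives
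$$\langle\mu\vee\nu,\xi\rangle+\langle\mu\wedge\nu,\xi'\rangle\le\langle\mu,\xi\rangle+\langle\nu,\xi'\rangle .$$
Add the last two inequalities. By (12), the left-hand side of the sum is at least $G(S\cup S',\xi)+G(S\cap S',\xi')$. Taking the infimum of the right-hand side over $\mu$ and $\nu$ proves (11). ∎

#### A.4.3 Establishing Theorem 3

Taking $\xi=\xi'=\mathbf 1$ in (11) shows that $Q(\mathbf 1)$ is support submodular. By Lemma 1 and (10), it contains $P$, so every job has a positive maximum rate in it.

We use Algorithm 2 on $Q(\mathbf 1)$ as the price rule. It satisfies (S1). By Theorem 2, after each event,
$$G(S,\mathbf 1)\ge w(S)\quad\text{for all }S\subseteq A,\qquad G(A,\mathbf 1)=w(A). \tag{13}$$

Let $\hat H$ and $\hat V$ be the functions $H$ and $V$ for the set $\hat P$. Choose $\xi\in\Xi$ with $\hat H(\alpha,A)=G(A,\xi)$, and let $E\subseteq A$. By (10), we may apply (11) with $S=A\setminus E$, $S'=A$ and $\xi'=\mathbf 1$. Together with (13), this gives
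$$
\begin{aligned}
\hat H(\alpha,A\setminus E)&\ge G(A\setminus E,\xi)\\
&\ge G(A,\xi)+G(A\setminus E,\mathbf 1)-G(A,\mathbf 1)\\
&\ge\hat H(\alpha,A)-w(E).
\end{aligned}
$$
Hence $\hat V(\alpha,A)=\hat H(\alpha,A)$, which is (S2) with $\gamma=1$.

Each $\hat X_j$ is convex and contains the origin, so $\frac1TQ(\mathbf 1)\subseteq Q(\frac1T\mathbf 1)$. By (10), the latter set is contained in $\hat P$. Therefore
$$\hat V(\alpha,A)=\hat H(\alpha,A)\ge\frac{G(A,\mathbf 1)}T=\frac{w(A)}T,$$
which is (S3) with $\kappa=T$.

The rule is thus $(1,T)$-stable for $\hat P$, and we run Algorithm 1 on $\hat P$. By Lemma 1, its rates lie in $(1+\varepsilon)\hat P\subseteq(1+\varepsilon)^2P$, and every schedule of speed $1$ for $P$ is also feasible for $\hat P$. Theorem 1 gives the competitive ratio
$$T\Lambda(\varepsilon)\le D(L+1)^{D-1}\Lambda(\varepsilon).\qquad∎$$
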